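\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\baselineskip=16pt

\title{Almost isometric finite covers\\
of locally symmetric manifolds,\\
and a measured form of Mostow rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Kahn and Markovi\'c \cite{KM} proved the conjecture of Ehrenpreis that any two closed hyperbolic surfaces have finite covers which are $(1+\eps)$-bi-Lipschitz equivalent, for every $\eps>0$. In higher dimensions Mostow's theorem \cite{Mo} forbids this for incommensurable manifolds. But that theorem needs an isomorphism of fundamental groups, and it says nothing once a small part of each cover is discarded. One is led to the {\it measured Ehrenpreis problem}:

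\smallskip\noindent
{\it Do two closed manifolds with the same symmetric universal cover $X$ always have finite covers which are $(1+\eps)$-bi-Lipschitz equivalent outside subsets of relative volume at most $\eps$?}
\smallskip

For hyperbolic three-manifolds a statement of this kind was proposed by Francaviglia, Frigerio and Martelli \cite{FFM}, who showed that it would identify stable complexity with simplicial volume. Weak forms of the surface conjecture had been proved earlier by Bowen \cite{Bo}. Obstructions are hard to find. Characteristic numbers, $L^2$-Betti numbers and simplicial volume are proportional to the volume, so they give none. The covers are arbitrary, and need not be regular or of congruence type. The discarded sets are arbitrary too, and removing them can change the fundamental group completely.

We settle the problem when $X$ is the {\it Cayley hyperbolic plane}, and when $X$ is {\it any irreducible symmetric space of noncompact type and rank at least $18$}. For these spaces the covers exist if and only if the two manifolds are {\it commensurable} [Corollary 4.4]. In particular, the answer is negative already for negatively curved manifolds.

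This follows from a strengthening of Mostow rigidity. In Theorem 4.1 we show that two closed manifolds modelled on such an $X$, which are $L$-bi-Lipschitz equivalent outside subsets of small relative volume, are {\it isometric}. The constant $L$ may be large, and the map need only be given on a Borel set. The proportion that may be discarded depends on $X$, on $L$ and on a lower bound for the injectivity radius. It does not depend on the volumes.

The main step is Theorem 3.1. It says that every small subset of one of these manifolds lies in a subset of comparable volume whose removal does not change the fundamental group. The larger set is a superlevel set of a function whose Hessian has at least three negative eigenvalues there. We obtain this function from a nonlinear integral equation, which can be solved because of the uniform decay of matrix coefficients established by Kostant \cite{Ko} and Oh \cite{Oh}.

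The closest earlier work is that of Fr\k{a}czyk and Lowe \cite{FL}. Using minimal submanifolds, they showed that a codimension two submanifold of small volume in a Cayley hyperbolic manifold can be homotoped to a set of lower dimension, and they deduced the stability of branched covers. The idea of weighing the spectral gap against the curvature of horospheres, in order to exclude small objects of codimension two, is theirs. Theorem 3.1 is a version of their principle for arbitrary subsets, which also holds in higher rank; our proof does not use their results. Partial traces of Hessians of averaged Busemann functions were used for topological purposes by Connell, McReynolds and Wang \cite{CMW}.

Our method does not decide the problem for real, complex or quaternionic hyperbolic spaces, and we leave aside the remaining spaces of rank less than $18$. See the remark at the end of Section 4.

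\section{The symmetric spaces and their spectral gaps}

Throughout the paper, $X$ is either the Cayley hyperbolic plane or an irreducible symmetric space of noncompact type and rank $r\geq18$. We put $n=\dim X$.

\bigskip\noindent
{\bf II.1. Notation~:} Write $X=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. A {\it closed $X$-manifold} is a quotient $M=\Gamma\backslash X$ by a torsion free cocompact lattice $\Gamma\subset G$. Every closed manifold covered by $X$ has a finite cover of this form. We denote by $\mu$ the Riemannian measure of $M$ divided by $\vol M$, and by $\|\cdot\|$ the norm of $L^2(\mu)$. For $E\subset M$, the open $t$-neighbourhood of $E$ is written $E^t$.

Let $\fa$ be a Cartan subspace, identified with its dual by the metric of $X$, and let $\fa^+$ be a closed Weyl chamber. Put $2\rho=\sum_{\alpha>0}m_\alpha\alpha$, where $m_\alpha$ is the multiplicity of the restricted root $\alpha$. Since the root system is irreducible, any two nonzero vectors of $\fa^+$ have positive inner product.

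Every pair of points of $X$ has the form $(x,y)=(go,ge^Ho)$, with $g\in G$ and a unique $H=H(x,y)\in\fa^+$. The formula for the volume in polar coordinates gives, for $\Psi\geq0$,
$$
\int_X\Psi(H(x,y))\,dy\ \leq\ C\int_{\fa^+}\Psi(H)\,e^{\la2\rho,H\ra}\,dH .
\leqno(2.1)
$$

\bigskip\noindent
{\bf II.2. Decay of matrix coefficients~:} Call $\eta\in\fa$ a {\it decay rate} if there is a constant $C$ such that
$$
|\la\pi(e^H)v,v'\ra|\ \leq\ C e^{-\la\eta,H\ra}\qquad(H\in\fa^+)
\leqno(2.2)
$$
for every unitary representation $\pi$ of $G$ without nonzero invariant vectors, and all $K$-fixed unit vectors $v,v'$. We use two published results.

First, normalize the Cayley plane to have curvature in $[-4,-1]$. Then $\fa=\mathbb R$, the positive roots are $1$ and $2$, with multiplicities $8$ and $7$, and $\rho=11$. By Kostant \cite{Ko} (see also \cite{Co}), the nontrivial irreducible spherical unitary representations have parameter in $i\mathbb R\cup[-5,5]$. Their spherical functions are bounded in absolute value by the one with parameter $5$, which is $O(e^{-6H})$. Thus {\it $\eta=6$ is a decay rate}.

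Second, let the rank be at least two. Let $\beta_1,\dots,\beta_q$ be distinct positive roots such that no $2\beta_i$ is a root, and no $\beta_i\pm\beta_j$ with $i\neq j$ is a root. By Oh \cite[Theorem 1.1]{Oh}, the left side of (2.2) is bounded by a constant times a product of Harish-Chandra functions of $PGL_2(\mathbb R)$, one for each $\beta_j$. Consequently {\it $(1-\theta)\cdot\frac12\sum_j\beta_j$ is a decay rate for every $\theta\in(0,1)$}.

\bigskip\noindent
{\bf II.3. An inequality for the roots~:} The restriction on $X$ enters only through the following lemma.

\medskip\noindent
{\bf Lemma 2.3.} {\it There are a decay rate $\eta$, a nonzero $\xi\in\fa^+$ and a number $\delta\in(0,1)$ such that

\smallskip\noindent
{\rm (a)} $\la2\rho-\eta,H\ra\leq(1-\delta)\la\xi,H\ra$ for all $H\in\fa^+$;

\smallskip\noindent
{\rm (b)} $\lambda:=\la\xi,2\rho-\xi\ra-2\max_{\alpha>0}\la\xi,\alpha\ra$ is positive.}

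\medskip\noindent
{\it Proof~:} For the Cayley plane take $\eta=6$, $\xi=17$ and $\delta=1/17$. Then $\lambda=85-68=17$.

Now let $r\geq18$. The root system is classical. Rescaling the inner product does not affect the assertions, so we may use the standard orthonormal coordinates. In type $A_r$ take
$$
\beta_j=e_j-e_{r+2-j},\qquad 1\leq j\leq q=\lfloor(r+1)/2\rfloor ,
$$
and in types $B_r$, $C_r$, $BC_r$, $D_r$ take
$$
\beta_j=e_{2j-1}+e_{2j},\qquad 1\leq j\leq q=\lfloor r/2\rfloor .
$$
These roots satisfy the hypothesis of Oh's theorem, and $q\geq9$. Put $\eta_0=\frac12\sum\beta_j$ and $\xi_0=2\rho-\eta_0$. For each simple root $\alpha$ we have $0\leq\la\eta_0,\alpha^\vee\ra\leq1$ and $\la2\rho,\alpha^\vee\ra\geq2$. Hence $\eta_0\in\fa^+$, and $\xi_0$ lies in the interior of $\fa^+$.

Let $m$ be the common multiplicity of the roots $e_i-e_j$. Consecutive coordinates of $2\rho$ differ by $2m$, and $\la\eta_0,\beta_j\ra=1$. So the positive numbers $t_j=\la\xi_0,\beta_j\ra$ form a decreasing arithmetic progression, and
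$$
\la\xi_0,2\rho-\xi_0\ra=\tfrac12\sum_jt_j>\tfrac q4\,t_1\geq\tfrac94\,t_1 .
$$
In type $A_r$ the highest root is $\beta_1$, so $\max_\alpha\la\xi_0,\alpha\ra=t_1$. In the other types this maximum is at most $\la\xi_0,2e_1\ra=t_1+2m$. There the step of the progression is $8m$, so $t_1>64m$. In all cases
$$
2\max_\alpha\la\xi_0,\alpha\ra\leq\tfrac{33}{16}\,t_1<\tfrac94\,t_1 .
$$
Thus (b) holds for $\xi_0$. By continuity it holds for $\xi=\xi_0+2\theta\eta_0$ when $\theta>0$ is small. Take $\eta=(1-\theta)\eta_0$. Then $\xi-(2\rho-\eta)=\theta\eta_0$ pairs positively with every nonzero vector of $\fa^+$, and (a) follows by compactness.
\hfill$\Box$

\section{Small sets and the fundamental group}

This section is devoted to the following result. It needs no assumption on the injectivity radius.

\medskip\noindent
{\bf Theorem 3.1.} {\it There are $\eps_0>0$ and $C_0$, depending only on $X$, with the following property. Let $M$ be a closed $X$-manifold, and let $E\subset M$ satisfy $\mu(E^1)\leq\eps_0$. Then there is a compact connected submanifold with boundary $W\subset M\setminus E$ such that $\pi_1(W)\to\pi_1(M)$ is an isomorphism and}
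$$
\mu\big((M\setminus W)^1\big)\ \leq\ C_0\,\mu(E^1).
$$

We need two lemmas. In what follows $P$ always denotes a subspace of {\it codimension two} in a tangent space, and $\tr_P$ is the trace of the restriction of a quadratic form to $P$. Constants in this section depend only on $X$, unless we say otherwise.

\bigskip\noindent
{\bf III.1. A substitute for the distance function~:} Fix $\eta,\xi,\delta,\lambda$ as in Lemma 2.3, and put $\ell=|\xi|$.

\medskip\noindent
{\bf Lemma 3.2.} {\it There is a smooth $G$-invariant function $u$ on $X\times X$ with $u(x,x)=0$ and
$$
u(x,y)\ \geq\ \la\xi,H(x,y)\ra-C ,
\leqno(3.3)
$$
which, as a function of $x$, satisfies}
$$
|\nabla u|\leq\ell,\qquad \tr_P\Hess u\ \geq\ \ell^2+\lambda .
\leqno(3.4)
$$

\noindent
{\it Proof~:} Let $N$ and $\overline N$ be the unipotent groups of the positive and the negative roots. Define $b:X\to\mathbb R$ by
$$
b(ve^Ho)=-\la\xi,H\ra\qquad(v\in N,\ H\in\fa).
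$$
This is $\ell$ times the Busemann function of the ray $e^{t\xi}o$. Its gradient has length $\ell$. The eigenvalues of its Hessian are $0$, with multiplicity $\dim\fa$, and the numbers $\la\xi,\alpha\ra$, $\alpha>0$, with multiplicities $m_\alpha$. Therefore
$$
\tr_P\Hess b\ \geq\ \la\xi,2\rho\ra-2\max_{\alpha>0}\la\xi,\alpha\ra\ =\ \ell^2+\lambda .
$$
For $\kappa\in K$ put $b_\kappa(x)=b(\kappa x)$, and set
$$
u_0(x)=\log\int_Ke^{b_\kappa(x)}\,d\kappa ,
$$
where $d\kappa$ is the Haar probability measure. Take averages with respect to the probability measure $e^{b_\kappa(x)-u_0(x)}d\kappa$. Then $du_0$ is the average of the $db_\kappa$, and $\Hess u_0$ is the average of the $\Hess b_\kappa$ plus the covariance of the $db_\kappa$. A covariance is positive semidefinite, so $u_0$ satisfies (3.4). The function $u_0$ is $K$-invariant and vanishes at $o$. Define $u(x,go)=u_0(g^{-1}x)$.

If $H=H(x,y)$, then $u(x,y)=u_0(e^{-H}o)$. Every $\kappa$ in a fixed small neighbourhood of the identity of $K$ can be written as $vza\bar v$. Here $v\in N$, the element $z\in K$ centralizes $\fa$, and $a\in\exp\fa$ and $\bar v\in\overline N$ lie in fixed compact sets. The function $b$ is invariant under $v$ and $z$, and $a$ changes it by a bounded constant. The elements $e^H\bar ve^{-H}$ stay bounded for $H\in\fa^+$, so $\bar ve^{-H}o$ is at bounded distance from $e^{-H}o$. Hence $b_\kappa(e^{-H}o)\geq\la\xi,H\ra-C$ for all these $\kappa$. Integrating over this neighbourhood gives (3.3).
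\hfill$\Box$

\bigskip\noindent
{\bf III.2. Two integral operators~:} By a {\it kernel} we mean a bounded, nonnegative, $G$-invariant Borel function $k$ on $X\times X$ which vanishes when $d(x,y)$ is large. It defines an operator
$$
w\ \longmapsto\ \int_Xk(\cdot,y)\,w(y)\,dy
$$
on functions on any closed $X$-manifold $\Gamma\backslash X$, regarded as $\Gamma$-invariant functions on $X$. This operator multiplies constants by the number $\int_Xk(o,y)\,dy$, and the same number bounds its norm on $L^2$.

\medskip\noindent
{\bf Lemma 3.5.} {\it There are two kernels, the first of them smooth, whose operators $T$ and $S$ have the following properties on every closed $X$-manifold. For every bounded Borel function $w\geq0$ and every point $x$,

\smallskip\noindent
{\rm (a)} $Tw(x)\geq\inf_{B(x,1)}w$;

\smallskip\noindent
{\rm (b)} $\tr_P\Hess(Tw)(x)\leq-\lambda\,Tw(x)+\frac\lambda4\inf_{B(x,1)}Sw$.

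\smallskip\noindent
For every $w\in L^2$ of mean zero,

\smallskip\noindent
{\rm (c)} $\|Sw\|\leq\frac12\|w\|$.}

\medskip\noindent
{\it Proof~:} Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $R\geq\ell$ be a parameter, and put
$$
k=\phi(u),\qquad \phi(t)=\frac{e^{\ell-t}\,\chi(t-R)}{\vol B(o,1)} .
$$
By (3.3) this is a smooth kernel. It defines $T$. If $d(x,y)\leq1$, then $u(x,y)\leq\ell$, and so $k(x,y)\geq1/\vol B(o,1)$. This gives (a).

Differentiating in $x$, we have
$$
\tr_P\Hess k=\phi''(u)\,\big|\,du|_P\big|^2+\phi'(u)\,\tr_P\Hess u .
$$
Where $u\leq R$, this is at most $-\lambda k$, by (3.4). Where $R\leq u\leq R+1$, the second term is nonpositive, while $k$ and the first term are $O(e^{-R})$. Hence there is a constant $C_1$, independent of $R$, such that
$$
\tr_P\Hess k\ \leq\ -\lambda k+\tfrac\lambda4\,C_1e^{-R}\,{\bf 1}_{\{u\leq R+1\}} .
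\leqno(3.6)
$$
Let $S$ be given by the kernel $s=C_1e^{-R}\,{\bf 1}_{\{u\leq R+1+\ell\}}$. Since $u$ is $\ell$-Lipschitz in its first variable, the last term of (3.6) at $(x,y)$ is at most $\frac\lambda4s(x',y)$ whenever $d(x,x')\leq1$. Integration against $w$ gives (b).

Finally, apply (2.2) to the representation of $G$ on the functions of mean zero in $L^2(\Gamma\backslash G)$. Together with (2.1), (3.3) and Lemma 2.3(a), it bounds the norm of $S$ on functions of mean zero by
$$
Ce^{-R}\int_{H\in\fa^+,\ \la\xi,H\ra\leq R+C}e^{\la2\rho-\eta,H\ra}\,dH
\ \leq\ C'(1+R)^{\dim\fa}\,e^{-\delta R}.
$$
The constants are independent of $R$ and $\Gamma$. Fix $R$ so large that the last expression is at most $\frac12$.
\hfill$\Box$

\bigskip\noindent
{\bf III.3. Construction of a Morse function~:} The operator $S$ is small on functions of mean zero, but it may be very large on constants. We therefore absorb the error term of Lemma 3.5(b) only where it exceeds a fixed threshold.

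\medskip\noindent
{\it Proof of Theorem 3.1~:} Let $\Lambda>0$ be the constant $S1$. Put $\eps_0=(2\Lambda)^{-2}$ and $\eps=\mu(E^1)\leq\eps_0$. Define
$$
w_0=0,\qquad w_{j+1}={\bf 1}_{E^1}+(Sw_j-1)_+ ,
$$
where $t_+=\max(t,0)$. This is an increasing sequence of bounded Borel functions.

We claim that $\|w_j\|\leq2\sqrt\eps$. Suppose this holds for some $j$, and let $c_j$ be the mean of $w_j$. Then $Sc_j=\Lambda c_j\leq2\Lambda\sqrt\eps\leq1$, and so
$$
(Sw_j-1)_+\ \leq\ |S(w_j-c_j)| .
$$
Lemma 3.5(c) now gives $\|w_{j+1}\|\leq\sqrt\eps+\frac12\|w_j\|\leq2\sqrt\eps$, which proves the claim.

As $M$ is compact, $S$ is bounded from $L^2$ to the bounded functions, with a norm that may depend on $M$. So the $w_j$ are uniformly bounded. Their limit $w$ satisfies
$$
w={\bf 1}_{E^1}+(Sw-1)_+ ,\qquad \|w\|\leq2\sqrt\eps .
\leqno(3.7)
$$

Consider the smooth function $f=Tw$. By Lemma 3.5(a) we have $f\geq1$ on $E$. By (3.7) we have $Sw\leq w+1$ everywhere, so Lemma 3.5(a) also gives $\inf_{B(x,1)}Sw\leq f(x)+1$. Lemma 3.5(b) then yields
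$$
\tr_P\Hess f\ \leq\ \tfrac\lambda4\,(1-3f).
\leqno(3.8)
$$
On the set $Z=\{f\geq2/5\}$ the right side is at most $-\lambda/20$.

Choose a Morse function $h$ so close to $f$ in the $C^2$ topology that $|h-f|<1/10$, and that $\tr_P\Hess h<0$ on $Z$ for all $P$. Choose a regular value $t\in(1/2,3/4)$ of $h$, and put $W=\{h\leq t\}$. Then
$$
E\ \subset\ M\setminus W\ \subset\ Z .
$$
At every point of $Z$ the Hessian of $h$ has at least three negative eigenvalues. Indeed, otherwise its $n-2$ largest eigenvalues would be nonnegative, and the corresponding eigenvectors would span a subspace $P$ of nonnegative trace. Thus all critical points of $h$ outside $W$ have index at least three. By Morse theory \cite{Mi}, the manifold $M$ is obtained from $W$, up to homotopy, by attaching cells of dimension at least three. Hence $W$ is nonempty and connected, and $\pi_1(W)\to\pi_1(M)$ is an isomorphism.

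It remains to estimate $\mu(Z^1)$. Suppose that $k(x,y)$ vanishes for $d(x,y)\geq R_0$. Let $T'$ be the operator with kernel $(\sup k)\,{\bf 1}_{\{d\leq R_0+1\}}$. If $d(x,x')\leq1$, then $f(x)\leq T'w(x')$. So $T'w\geq2/5$ on $Z^1$. By Chebyshev's inequality and (3.7),
$$
\mu(Z^1)\ \leq\ \tfrac{25}4\,\|T'w\|^2\ \leq\ C_0\,\eps .
$$
This proves the theorem.
\hfill$\Box$

\section{Almost isometric if and only if isometric}

\noindent
{\bf IV.1. The rigidity theorem~:} Fix $L\geq1$ and $0<\iota\leq1$. Let $M_1$ and $M_2$ be closed manifolds of injectivity radius at least $\iota$. We call them {\it $(L,\eps)$-close at scale $\iota$} if there are Borel sets $A_i\subset M_i$, with $\mu(M_i\setminus A_i)\leq\eps$, and a bijection
$$
\varphi:A_1\longrightarrow A_2
$$
such that $\varphi$ and $\varphi^{-1}$ are $L$-Lipschitz on all pairs of points at distance at most $\iota$. Distances are measured in $M_1$ and $M_2$. Nothing else is assumed about the sets $A_i$.

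\medskip\noindent
{\bf Theorem 4.1.} {\it Let $X$ be the Cayley hyperbolic plane, or an irreducible symmetric space of noncompact type and rank at least $18$. For all $L$ and $\iota$ there is an $\eps=\eps(X,L,\iota)>0$ such that any two closed $X$-manifolds which are $(L,\eps)$-close at scale $\iota$ are isometric.}

\medskip
In this section constants may depend on $X$, $L$ and $\iota$. Put $\tau=\iota/(20L^2)$, and let $U_i=A_i^{\,\tau}$ be the open $\tau$-neighbourhood of $A_i$. For every $E\subset M_i$ we have
$$
\vol(E^1)\ \leq\ C\vol(E^\tau).
\leqno(4.2)
$$
To see this, take a maximal $2\tau$-separated subset of $E$. The $\tau$-balls around its points are embedded, disjoint and contained in $E^\tau$, while the concentric balls of radius $1+2\tau$ cover $E^1$.

\bigskip\noindent
{\bf IV.2. From Borel sets to fundamental groups~:} We first replace $\varphi$ and its inverse by maps defined on open sets.

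\medskip\noindent
{\bf Lemma 4.3.} {\it There are continuous maps $F_1:U_1\to M_2$ and $F_2:U_2\to M_1$ such that

\smallskip\noindent
{\rm (a)} $d(F_1(x),\varphi(a))\leq2L\tau$ whenever $a\in A_1$ and $d(x,a)<\tau$;

\smallskip\noindent
{\rm (b)} the map $F_2\circ F_1:F_1^{-1}(U_2)\to M_1$ is homotopic to the inclusion.}

\medskip\noindent
{\it Proof~:} Take a locally finite partition of unity $(\theta_j)$ on $U_1$, where $\theta_j$ is supported in a ball $B(a_j,\tau)$ with $a_j\in A_1$. Let $a\in A_1$ and $d(x,a)<\tau$. All the points $\varphi(a_j)$ with $\theta_j(x)>0$ lie in the ball of radius $2L\tau\leq\iota/10$ about $\varphi(a)$. This ball is isometric to a convex ball of $X$. Let $F_1(x)$ be the Riemannian centre of mass \cite{Ka} of these points, with weights $\theta_j(x)$. It does not depend on $a$, it is continuous in $x$, and it lies in the same ball. This proves (a). Define $F_2$ from $\varphi^{-1}$ in the same way.

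Let $x\in F_1^{-1}(U_2)$. Choose $a\in A_1$ within $\tau$ of $x$, and $a'\in A_2$ within $\tau$ of $F_1(x)$. Then $d(a',\varphi(a))\leq3L\tau\leq\iota$, so $d(\varphi^{-1}(a'),a)\leq3L^2\tau$. It follows that
$$
d(F_2F_1(x),x)\ \leq\ 2L\tau+3L^2\tau+\tau\ <\ \iota .
$$
The unique shortest geodesics from $x$ to $F_2F_1(x)$ give the homotopy in (b).
\hfill$\Box$

\medskip\noindent
{\it Proof of Theorem 4.1~:} We apply Theorem 3.1 twice, first in $M_2$ and then in $M_1$. Assume $\eps\leq1/2$. The maps $\varphi$ and $\varphi^{-1}$ multiply volumes by at most $L^n$. In particular, $\vol M_2\leq2L^n\vol M_1$.

Put $E_2=M_2\setminus U_2$. Its $\tau$-neighbourhood misses $A_2$, so (4.2) gives $\mu(E_2^1)\leq C\eps$. If $\eps$ is small, Theorem 3.1 provides a connected $W_2\subset U_2$ whose inclusion in $M_2$ induces an isomorphism of fundamental groups, and for which
$$
\mu\big((M_2\setminus W_2)^1\big)\leq C\eps .
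$$

Put $E_1=M_1\setminus F_1^{-1}(W_2)$. Suppose that $a\in A_1$ is at distance less than $\tau$ from a point $x\in E_1$. Then $x\in U_1$, and $F_1(x)\notin W_2$. By Lemma 4.3(a) we get $\varphi(a)\in(M_2\setminus W_2)^1$. Therefore
$$
\vol(E_1^\tau)\ \leq\ \eps\vol M_1+L^n\vol\big((M_2\setminus W_2)^1\big)\ \leq\ C\eps\vol M_1 .
$$
By (4.2), Theorem 3.1 applies to $E_1$ as well, once $\eps$ is small in terms of $X$, $L$ and $\iota$. We obtain a connected $W_1\subset F_1^{-1}(W_2)$ whose inclusion in $M_1$ induces an isomorphism of fundamental groups.

By Lemma 4.3(b), the composition
$$
W_1\ \stackrel{F_1}{\longrightarrow}\ W_2\ \stackrel{F_2}{\longrightarrow}\ M_1
$$
is homotopic to the inclusion. So we have homomorphisms
$$
\pi_1(M_1)\ \stackrel{\sigma}{\longrightarrow}\ \pi_1(M_2)\ \stackrel{\sigma'}{\longrightarrow}\ \pi_1(M_1)
$$
whose composition is an isomorphism. In particular $\sigma$ is injective and $\sigma'$ is surjective.

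The cover of $M_2$ corresponding to the image of $\sigma$ is aspherical, and hence homotopy equivalent to $M_1$. Its $n$-th homology with $\mathbb Z/2$ coefficients is nonzero, so it is compact. Thus the image of $\sigma$ has finite index. The kernel of $\sigma'$ meets this image trivially, so it is finite. Since $\pi_1(M_2)$ is torsion free, $\sigma'$ is an isomorphism. By Mostow's theorem \cite{Mo}, the manifolds $M_1$ and $M_2$ are isometric.
\hfill$\Box$

\bigskip\noindent
{\bf IV.3. The measured Ehrenpreis problem~:} Two manifolds are {\it commensurable} if they have isometric finite covers. The injectivity radius does not decrease on passing to a cover, and the number $\eps$ in Theorem 4.1 is independent of the volume. The theorem therefore applies to all finite covers at once.

\medskip\noindent
{\bf Corollary 4.4.} {\it Let $X$ be as in Theorem 4.1, and let $M_1,M_2$ be closed $X$-manifolds of injectivity radius at least $\iota$. The following are equivalent:

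\smallskip\noindent
{\rm (a)} for every $\eps>0$ they have finite covers which are $(1+\eps,\eps)$-close at scale $\iota$;

\smallskip\noindent
{\rm (b)} there is an $L$ such that, for every $\eps>0$, they have finite covers which are $(L,\eps)$-close at scale $\iota$;

\smallskip\noindent
{\rm (c)} they are commensurable.}

\medskip\noindent
{\it Proof~:} Clearly (c) implies (a), and (a) implies (b). Theorem 4.1, applied to the covers, shows that (b) implies (c).
\hfill$\Box$

\medskip
The group $G$ has cocompact arithmetic lattices defined over infinitely many different number fields \cite{B}, \cite{BH}, and the field of definition is a commensurability invariant. So for each of our spaces $X$ there are infinitely many closed $X$-manifolds, no two of which satisfy (a).

\medskip\noindent
{\it Remark~:} The proofs apply to any irreducible symmetric space for which the conclusion of Lemma 2.3 holds. It does not hold for the other spaces of rank one. Real and complex hyperbolic spaces have no positive decay rate. For quaternionic hyperbolic space of quaternionic dimension at least two the best rate is $2$, whereas conditions (a) and (b) together require a rate greater than $4$.

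\end{document}
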